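\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title{Totally aspherical parameters for symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Str}{\mathcal{O}}
\newcommand{\param}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Gr}{\operatorname{Gr}}
\newtheorem{Thm}{Theorem}[section]
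\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\begin{document}
\begin{abstract}
We study the parameters for which a quantization of a conical symplectic singularity is a simple algebra. For Cherednik algebras these are Losev's totally aspherical parameters. We prove that, as soon as one such parameter exists, their complement is exactly a locally finite union of affine hyperplanes, and that every nonzero prime ideal contains a nonzero ideal that deforms along one of these hyperplanes. This applies to all conical symplectic resolutions and to all symplectic reflection algebras. As an application, we list the simple quantized quiver varieties of finite and affine type.
\end{abstract}
\maketitle

\section{Introduction}
Let $Y$ be a conical symplectic singularity and $\rho:X\to Y$ a $\Q$-factorial terminalization. The filtered quantizations of $\C[Y]$ form a family $\A_\lambda$ indexed by $\lambda\in\param:=H^2(X^{reg},\C)$, see \cite{orbit}. Examples include central reductions of enveloping algebras and of finite W-algebras, quantized quiver varieties, and the spherical subalgebras $eH_ce$ of symplectic reflection algebras.

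For a Rational Cherednik algebra $H_c$, Losev \cite{tot} calls $c$ \emph{totally aspherical} if $e$ kills every torsion module in the category $\mathcal{O}$. He shows that this is the condition under which the Harish-Chandra module represents the KZ functor, and that it is equivalent to the simplicity of $eH_ce$. The last condition makes sense for any $Y$. So we set
$$\Sigma:=\{\lambda\in\param\mid \A_\lambda\text{ is not simple}\}$$
and call the points of $\param\setminus\Sigma$ totally aspherical. The purpose of this paper is to describe the shape of $\Sigma$.

The set $\Sigma$ is known in some families, for instance for enveloping algebras \cite{BJ}, hypertoric varieties \cite{MV} and Gieseker spaces \cite{Gies}. For symplectic reflection algebras, \cite[Theorem 4.2.1]{sraco} shows that $\Sigma$ is \emph{contained} in a countable union of hyperplanes. A statement of this kind does not tell us what happens on the hyperplanes, or where several of them meet, and that is where the interesting totally aspherical parameters are. For the groups $G(\ell,1,n)$, \cite[Theorem 3.1]{tot} gives a sufficient condition, and \cite[Remark 3.3]{tot} leaves the exact answer open.

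The space $\param$ contains finitely many distinguished linear hyperplanes, Namikawa's \emph{walls}, and a lattice $\Lambda$ of classes of line bundles, see Subsection \ref{SS_term}. Here is our main result.

\begin{Thm}\label{Thm:main}
Suppose that $\Sigma\neq\param$. Then $\Sigma$ is a union of affine hyperplanes, each parallel to a wall. These hyperplanes lie in finitely many $\Lambda$-orbits, and all but finitely many members of each of these orbits are contained in $\Sigma$.
\end{Thm}

The hypothesis holds when $X$ is smooth (Remark \ref{Rem:hyp}) and when $Y=V/\Gamma$ for a finite subgroup $\Gamma\subset\operatorname{Sp}(V)$ (by the result of \cite{sraco} just quoted). It is conjectured to hold always, see \cite[Conjecture 3.1]{der} and \cite[Section 5]{LMM}. We do not prove that conjecture here.

In fact, the hyperplanes account for each ideal separately. For enveloping algebras, the next theorem corresponds to the classical fact that a non-minimal primitive ideal has a nonempty $\tau$-invariant. We write $\A_H$ for the restriction of the family $(\A_\lambda)$ to $H\subset\param$.

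\begin{Thm}\label{Thm:primes}
Suppose that $\Sigma\neq\param$, and let $I$ be a nonzero prime ideal of $\A_\lambda$. Then there are a hyperplane $H\subset\Sigma$ through $\lambda$ and a prime ideal $\mathcal{P}\subset\A_H$ with $\mathcal{P}\cap\C[H]=0$, such that the image of $\mathcal{P}$ in $\A_\lambda$ is nonzero and is contained in $I$.
\end{Thm}

Which hyperplanes occur is a local question in relative Picard rank one. For every wall $\Pi$, choose a terminalization whose ample cone has a facet in $\Pi$, and let $\bar X_\Pi$ be the contraction given by this facet. The parameter $\lambda$ defines a quantization $\bar\D^\Pi_\lambda$ of $\bar X_\Pi$.

\begin{Cor}\label{Cor:local}
Suppose that $\Sigma\neq\param$. The algebra $\A_\lambda$ is simple if and only if the sheaf of algebras $\bar\D^\Pi_\lambda$ is simple for every wall $\Pi$.
\end{Cor}

Section \ref{S_families} recalls the necessary background and studies how ideals behave in families. The three results above are proved in Section \ref{S_main}. In Section \ref{S_quiver} we use Theorem \ref{Thm:main} to compute $\Sigma$ for all quiver varieties of finite and affine type (Theorem \ref{Thm:quiver}). This includes all wreath products and, in particular, the groups $G(\ell,1,n)$.

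\section{Ideals in families of quantizations}\label{S_families}
\subsection{Reminder on terminalizations}\label{SS_term}
The facts in this subsection and the next can be found in \cite[Sections 2.2, 2.3, 3.2]{der}. They build on \cite{Nam,BPW}; see also \cite[Section 2]{wall}.

Put $2n=\dim Y$, and let $-d$ be the degree of the Poisson bracket. The variety $Y$ has finitely many symplectic leaves, \cite{Kal}. Both $X$ and $Y$ have rational singularities and trivial canonical sheaves. By the Kawamata--Viehweg theorem, nef line bundles on $X$ have no higher cohomology. The morphism $\rho$ is semismall, so
\begin{equation}\label{eq:semismall}
\operatorname{codim}_Y\operatorname{Supp}H^i(X,\mathcal{F})\geqslant 2i
\end{equation}
for every coherent sheaf $\mathcal{F}$.

The Chern class identifies $\C\otimes\Pic(X^{reg})$ with $\param$. Let $X_\param$ be the universal Poisson deformation of $X$ and $Y_\param$ its affinization. The symplectic form on the fiber $X_\zeta$ has class $\zeta$. The morphism $X_\zeta\to Y_\zeta$ is an isomorphism precisely when $\zeta$ avoids finitely many rational hyperplanes, the \emph{walls}.

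The walls cut the real form of $\param$ into chambers. Each chamber is the ample cone of a terminalization, provided we allow the identification of its second cohomology with $\param$ to be twisted by the Namikawa Weyl group. We always allow this. The variety $Y_\param$ is the same for all chambers. All morphisms $X_\param\to Y_\param$ are isomorphisms over a common open subset $Y^0_\param\supset Y^{reg}$, whose complement in each $X_\param$ has codimension at least $2$.

We write $\Lambda\subset\param$ for the lattice of classes that come from line bundles on all terminalizations. It has finite index in the image of $\Pic(X^{reg})$.

\subsection{Reminder on quantizations}\label{SS_quant}
The deformation $X_\param$ has a canonical quantization $\D_\param$, a sheaf of complete filtered algebras in the conical topology. Its specialization $\D_\lambda$ quantizes $X$, and $\D_\lambda^{opp}\cong\D_{-\lambda}$. The algebra $\A_\param:=\Gamma(\D_\param)$ does not depend on the chamber. It is free over $\C[\param]$ with fibers $\A_\lambda=\Gamma(\D_\lambda)$. For a commutative $\C[\param]$-algebra $S$ we put $\A_S:=S\otimes_{\C[\param]}\A_\param$.

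In the standard filtration of $\A_\param$, the space $\param^*$ has degree $d$ and $\gr\A_\param=\C[Y_\param]$. Taking the $S$-spans of its terms, we get the \emph{relative filtration} of $\A_S$, with associated graded Poisson algebra $S\otimes\C[Y]$. In particular, if $S$ is a field, then it is the center of $\A_S$. So the simplicity of $\A_S$ is not affected by extending this field.

For $\psi\in\Lambda$, the line bundle $\Str(\psi)$ quantizes to an invertible $\D_\param$-bimodule $\D_{\param,\psi}$. It specializes to a $\D_{\lambda+\psi}$-$\D_\lambda$-bimodule $\D_{\lambda,\psi}$. Put $\A_{\param,\psi}:=\Gamma(\D_{\param,\psi})$. We need the following facts, see \cite[Proposition 3.2, Lemma 3.3]{der} and the proof of that lemma.
\begin{itemize}
\item[(i)] $\A_{\param,\psi}$ is the space of sections over $Y^0_\param$, and does not depend on the chamber.
\item[(ii)] If $\psi$ is nef on $X$, then $\A_{\param,\psi}$ is flat over $\C[\param]$ with fibers $\Gamma(\D_{\lambda,\psi})$, and $\gr\Gamma(\D_{\lambda,\psi})=\Gamma(X,\Str(\psi))$.
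\item[(iii)] If $\psi$ is ample on $X$, then for every $\lambda$ and all $k\gg0$ abelian localization holds for $(X,\lambda+k\psi)$. That is, $\Gamma$ and $\D_{\lambda+k\psi}\otimes_{\A_{\lambda+k\psi}}\bullet$ are inverse equivalences between coherent and finitely generated modules.
\end{itemize}

We also need a general property of bimodules.
\begin{itemize}
\item[(iv)] Let $M$ be an $\A_\lambda$-$\A_\mu$-bimodule that is finitely generated on each side. Then its left annihilator is nonzero if and only if its right annihilator is.
\end{itemize}
Indeed, the quotients by the two annihilators have the same GK dimension as $M$, \cite[Chapter 5]{KL}, while proper quotients of the domains $\A_\lambda,\A_\mu$ have GK dimension less than $2n$.

Ideals are always two-sided. A sheaf of algebras is \emph{simple} if it has no nonzero proper coherent ideals. The microlocalization of an ideal is again an ideal, so the sheaf of ideals generated by a set of global sections is coherent.

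\subsection{Specialization}
Here we show that non-simplicity is preserved under specialization. A related statement on supports of Harish-Chandra bimodules is \cite[Proposition 2.10]{der}.

\begin{Lem}\label{Lem:center}
Let $\kappa\supset\C$ be a field and $N$ a finitely generated Poisson $\kappa[Y]$-module. Then the space $\{x\in N\mid\{\kappa[Y],x\}=0\}$ is finite dimensional over $\kappa$.
\end{Lem}
\begin{proof}
A maximal associated prime $\mathfrak{q}$ of $N$ is Poisson, so it is the ideal of the closure of a leaf. The elements of $N$ killed by $\mathfrak{q}$ form a nonzero Poisson submodule, which is torsion free over $\kappa[Y]/\mathfrak{q}$. By Noetherian induction we may assume that this submodule is $N$. The only rational functions on a leaf killed by all Hamiltonian vector fields are the constants. Hence central elements of $N$ that are linearly independent over $\kappa$ remain so over $\kappa[Y]/\mathfrak{q}$. Their number is at most the generic rank of $N$.
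\end{proof}

\begin{Lem}\label{Lem:DVR}
Let $O$ be a $\C[\param]$-algebra that is a discrete valuation ring with uniformizer $t$. Let $C$ be a quotient algebra of $\A_O$ such that $O\to C$ is injective. Then $t$ is not invertible in $C$.
\end{Lem}
\begin{proof}
Otherwise the center of $C$ contains the fraction field $K$ of $O$. Give $C$ the relative filtration. The $O$-modules $K\cap C_{\leqslant i}$, $i\geqslant0$, are finitely generated, contain $O$ and exhaust $K$. So infinitely many of their successive quotients are nonzero torsion modules. Thus the kernel of $t$ in $\gr C$ has nonzero Poisson central elements in infinitely many degrees. This contradicts Lemma \ref{Lem:center} with $\kappa=O/(t)$.
\end{proof}

\begin{Prop}\label{Prop:spec}
For an irreducible closed subvariety $Z\subset\param$, the following conditions are equivalent.
\begin{itemize}
\item[(a)] $\A_{\C(Z)}$ is not simple.
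\item[(b)] $Z\subset\Sigma$.
\item[(c)] There are $D$ and a Zariski dense subset $Z'\subset Z$ such that, for each $\lambda\in Z'$, some proper ideal of $\A_\lambda$ contains a nonzero element of degree at most $D$.
\end{itemize}
\end{Prop}
\begin{proof}
We may assume that $\dim Z>0$. Suppose (a) holds, and let $\lambda\in Z$. Choose a discrete valuation ring $O$ of $\C(Z)$ centered at $\lambda$, with uniformizer $t$ and residue field $\kappa$. Intersect a nonzero proper ideal of $\A_{\C(Z)}$ with $\A_O$. The intersection contains an element not divisible by $t$, so its image in $\kappa\otimes\A_\lambda$ is nonzero. The image is proper by Lemma \ref{Lem:DVR}. This gives (b).

Condition (b) implies (c) because $Z$ is not a countable union of proper subvarieties.

Assume (c). Choose an ultrafilter on $Z'$ containing all nonempty Zariski open subsets, and let $K$ be the corresponding ultrapower of $\C$. Then $\C(Z)\subset K$, and $\A_K$ is the subalgebra of elements of bounded degree in the ultraproduct of the $\A_\lambda$. The ultraproduct of the given ideals meets $\A_K$ in a nonzero proper ideal. This implies (a).
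\end{proof}

\subsection{Sheaves of ideals}
Take a face of the nef cone of $X$, and let $\Pi\subset\param$ be its span. The face defines a contraction $\pi:X\to\bar X$ over $Y$ with $R\pi_*\Str_X=\Str_{\bar X}$. The sheaf $\bar\D_\lambda:=\pi_*\D_\lambda$ quantizes $\bar X$, and the classes of line bundles on $\bar X$ span $\Pi$.

\begin{Prop}\label{Prop:sheaf}
The sheaf $\bar\D_\lambda$ is not simple if and only if $\lambda+\Pi\subset\Sigma$.
\end{Prop}
\begin{proof}
Let $\I\subset\bar\D_\lambda$ be a nonzero proper ideal, and let $F\subsetneq\bar X$ be the subscheme defined by $\gr\I$. Suppose $\psi\in\Lambda$ comes from $\bar X$. Conjugating $\I$ by the quantized line bundle $\pi_*\D_{\lambda,\psi}$ gives an ideal $\I^\psi\subset\bar\D_{\lambda+\psi}$ with $\gr\I^\psi=\gr\I$. Hence
$$\dim\Gamma(\bar\D_{\lambda+\psi}/\I^\psi)_{\leqslant D}\leqslant\dim\Gamma(\Str_F)_{\leqslant D}.$$
The right hand side does not depend on $\psi$, and is less than $\dim\C[Y]_{\leqslant D}$ for large $D$. So the proper ideals $\Gamma(\I^\psi)\subset\A_{\lambda+\psi}$ contain nonzero elements of bounded degree. By Proposition \ref{Prop:spec}, $\lambda+\Pi\subset\Sigma$.

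Conversely, let $\lambda+\Pi\subset\Sigma$. If $\Pi=0$, then $\bar X=Y$ and there is nothing to prove. Otherwise, let $\zeta\in\Lambda$ be the pull-back of an ample class on $\bar X$. Let $L$ be the line $\lambda+\C\zeta$, with a coordinate $t$ vanishing at $\lambda$. By Proposition \ref{Prop:spec}, there is a nonzero proper ideal $\I\subset\A_L$ such that $\A_L/\I$ is torsion free over $\C[t]$. Its image $I$ in $\A_\lambda$ is nonzero. We will show that $I$ generates a proper ideal of $\bar\D_\lambda$.

The scheme $\bar X_{\C\zeta}:=\operatorname{Proj}\bigoplus_{k\geqslant0}\Gamma(X_{\C\zeta},\Str(k\zeta))$ is a flat deformation of $\bar X$, quantized by the push-forward $\bar\D_L$ of $\D_L$. It coincides with $Y_{\C\zeta}$ over $t\neq0$. Indeed, on $X_\zeta$ the class $\zeta$ is that of a holomorphic $2$-form, so it vanishes on complete curves. (If $X_\zeta$ is singular, compare the two classes on a resolution. They differ by a relatively numerically trivial exceptional divisor, which is zero by the negativity lemma.)

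Put $\Cc:=\bar\D_L/\bar\D_L\I\bar\D_L$. Over $t\neq0$ this is the microlocalization of $\A_L/\I$ for the standard filtration. It is nonzero there: otherwise $t$ would be nilpotent in $\gr(\A_L/\I)$, and Lemma \ref{Lem:center} would make the center of $\A_L/\I$ finite dimensional. Nonzero polynomials in $t$ are invertible in $\bar\D_L$ over $t\neq0$. So $\C[t]$ embeds into the image $C$ of $\A_L$ in $\Gamma(\Cc)$.

If $I$ generates the unit ideal of $\bar\D_\lambda$, then $t$ is invertible in $\Gamma(\Cc)$. Since $\Gamma(\Cc)$ is a Noetherian $C$-module, the chain $Ct^{-i}$ stabilizes, and so $t^{-1}\in C$. After localizing $\C[t]$ at $0$, this contradicts Lemma \ref{Lem:DVR}.
\end{proof}

\begin{Rem}\label{Rem:hyp}
Taking $\bar X=X$, we see that $\Sigma\neq\param$ if and only if $\D_\lambda$ is simple for some, equivalently for all, $\lambda$. If $X$ is smooth, then $\Str_X$ has no nonzero proper Poisson ideals, so $\Sigma\neq\param$. For $Y=V/\Gamma$, the simplicity of all $\D_\lambda$ was deduced from generic simplicity in \cite[Theorem 1.1]{der}.
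\end{Rem}

\section{Purity of the non-simple locus}\label{S_main}
\subsection{Setting and key ideas}
Throughout this section, $\Sigma\neq\param$. Fix $\chi\in\Lambda$ outside the walls, and let $X^\pm$ be the terminalization on which $\pm\chi$ is ample.

For $i,j\in\Z$, let $\B_{ij}$ be the bimodule $\A_{\param,(i-j)\chi}$. We shift its $\C[\param]$-module structure so that its fiber $B_{ij}$ at $\lambda$ is a bimodule over $A_i:=\A_{\lambda+i\chi}$ and $A_j$. By (i), there are associative $\C[\param]$-bilinear products $\B_{ij}\times\B_{jl}\to\B_{il}$. Write $\D^\pm_{ij}$ for the sheaf $\D_{\lambda+j\chi,(i-j)\chi}$ on $X^\pm$. By (ii), \emph{all} the $\B_{ij}$ are flat over $\C[\param]$, and
$$B_{ij}=\Gamma(X^+,\D^+_{ij})\text{ if }i\geqslant j,\qquad B_{ij}=\Gamma(X^-,\D^-_{ij})\text{ if }i\leqslant j.$$
Restricting to $Y^{reg}$ and taking symbols, we see that a product of nonzero elements of $B_{ij}$ and $B_{jl}$ is nonzero.

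Now fix $\lambda$. By (iii), we can choose $k>0$ so that abelian localization holds for $(X^+,\pm\lambda+i\chi)$ and $(X^-,\pm\lambda-i\chi)$ for all $i\geqslant k$. We abbreviate the indices $\pm k$ to $\pm$. Every statement below remains true with $+$ and $-$ interchanged.

The proof is based on the multiplication map
\begin{equation}\label{eq:mult}
B_{+-}\otimes_{A_-}B_{-0}\to B_{+0}.
\end{equation}
We show that the derived tensor product on the left has no higher homology (Proposition \ref{Prop:Tor}). This gives a Hartogs principle in the parameter: if (\ref{eq:mult}) is an isomorphism in codimension one, then it is an isomorphism. On the other hand, the functor $\RHom(B_{+-},\bullet)$ raises the cohomological degree of every module with nonzero annihilator (Proposition \ref{Prop:long}). Passing back and forth between $X^+$ and $X^-$, we conclude that $A_0$ has no such modules. Cohen--Macaulay properties are used in a similar spirit for Bernstein--Sato ideals in \cite{BVWZ}.

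\subsection{Translation bimodules}
We call a module \emph{unfaithful} if its annihilator is nonzero.

\begin{Lem}\label{Lem:basic}
The following holds.
\begin{enumerate}
\item The $A_+$-module $B_{+0}$ has finite projective dimension, and $\Ext^i_{A_+}(B_{+0},A_+)=H^i(X^+,\D^+_{0+})$.
\item Let $I\subset A_0$ be a nonzero ideal. The $A_+$-modules $N_s:=\Tor^{A_0}_s(B_{+0},A_0/I)$ are unfaithful, and the left module $A_0/I$ has a finite filtration by subquotients of the modules $\Ext^s_{A_+}(B_{+0},N_s)$.
\item If $N$ is an unfaithful $A_+$-module, then the $A_-$-modules $\Ext^q_{A_+}(B_{+-},N)$ are unfaithful.
\end{enumerate}
\end{Lem}
\begin{proof}
By abelian localization, a free resolution of $B_{+0}$ localizes to a resolution of $\D^+_{+0}$, and coherent $\D^+_{++}$-modules have no higher cohomology. So, for finitely generated $N$,
$$\RHom_{A_+}(B_{+0},N)=R\Gamma(X^+,\D^+_{0+}\otimes_{A_+}N).$$
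This gives (1), and also $\RHom_{A_+}(B_{+0},B_{+0})=A_0$. It follows that
$$\RHom_{A_+}(B_{+0},B_{+0}\otimes^L_{A_0}A_0/I)=A_0/I,$$
and the associated spectral sequence gives the filtration in (2). The bimodules $N_s$ are finitely generated on each side and are killed by $I$ on the right. So they are unfaithful by (iv).

For (3), let $J$ be the annihilator of $N$. Then
$$\RHom_{A_+}(B_{+-},N)=\RHom_{A_+/J}(A_+/J\otimes^L_{A_+}B_{+-},N).$$
By (iv), each $\Tor_s^{A_+}(A_+/J,B_{+-})$ has a nonzero annihilator in $A_-$. A finite product of these annihilators kills $\Ext^q$.
\end{proof}

For symplectic resolutions, the next proposition is part of the analysis of the long wall-crossing functor in \cite{BL,wall}. We give a direct proof that covers singular terminalizations.

\begin{Prop}\label{Prop:long}
We have $JB_{+-}=B_{+-}$ for every nonzero ideal $J\subset A_+$. Hence $\Hom_{A_+}(B_{+-},N)=0$ for every unfaithful $A_+$-module $N$.
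\end{Prop}
\begin{proof}
All sheaves in this proof are on $X^+$. Suppose the claim fails, and let $J$ be maximal among the nonzero ideals with $JB_{+-}\neq B_{+-}$. Then $J$ is prime, and it is the left annihilator of $B_{+-}/JB_{+-}$. Put $\bar A:=A_+/J$. Let $V\subsetneq Y$ be its associated variety and $r:=\dim V$.

Consider the right $\D_{jj}$-modules $\M_j:=\D_{+j}/J\D_{+j}$. They are twists of one another by quantized line bundles. For $j\leqslant-k$, abelian localization holds for right $\D_{jj}$-modules. So $M_j:=\Gamma(\M_j)$ equals $B_{+j}/JB_{+j}$, and it is a faithful left $\bar A$-module.

\emph{Step 1: the multiplicity of $M_j$ is bounded.} For a finitely generated left or right $\bar A$-module $M$, let $e(M)$ be the sum of the multiplicities of $\gr M$ along the $r$-dimensional components of $V$. This function is additive and vanishes on torsion modules. So $e(M)/e(\bar A)$ is the rank of $M$ over the Goldie quotient ring of $\bar A$. Consequently $e(M)=e(\Hom_{\bar A}(M,\bar A))$. Also, $e(M_j)>0$: since $M_j$ is finitely generated on the right, $\bar A$ embeds into a finite sum of copies of $M_j$.

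Let $\N:=\D_{++}/\D_{++}J$. Abelian localization for left modules gives
$$\Hom_{\bar A}(M_j,\bar A)=\Hom_{A_+}(B_{+j},\bar A)=\Gamma(\D_{j+}\otimes\N).$$
The associated graded of this right $\bar A$-module embeds into $\Gamma(\gr\N\otimes\Str((j-k)\chi))$. Over the generic point of a component of $V$, the sheaf $\gr\N$ lives on a projective scheme over an Artinian ring. The sections of its sufficiently negative twists come from its maximal subsheaf with finite support. Hence $e(M_j)$ stays bounded as $j\to-\infty$.

\emph{Step 2: a sheaf of ideals.} For $j\ll0$, Serre vanishing gives $\gr M_j=\Gamma(\gr\M_j)$. So $e(M_j)$ is a sum of Hilbert polynomials in $k-j$, one for each $r$-dimensional component of $V$. Let $F$ be the common support of the sheaves $\M_j$. By Step 1, the fiber of $F\to V$ over the generic point of some component is finite and nonempty. Choose a conical affine open subset meeting this fiber. After inverting a suitable homogeneous $f\in\C[Y]$, we get a conical affine open $U\subset\rho^{-1}(Y_f)$ such that $F\cap U$ is nonempty and finite over $Y_f$. Then $F\cap U$ is open and closed in $F\cap\rho^{-1}(Y_f)$. So, for a fixed $j\ll0$, the map $(\gr M_j)[f^{-1}]\to\gr\M_j(U)$ is onto.

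Lift $f$ to $\hat f\in A_+$. Left multiplication by $\hat f$ is bijective on the complete filtered module $\M_j(U)$, and the elements $\hat f^{-l}x$ with $x\in M_j$, $l\geqslant0$, span a dense subspace. The right annihilator $J'\subset A_j$ of $M_j$ is nonzero by (iv). It kills this dense subspace, and therefore kills $\M_j(U)\neq0$. So $J'$ generates a nonzero proper ideal of $\D_{jj}$. This contradicts Remark \ref{Rem:hyp}.
\end{proof}

The following vanishing is our main tool. Its proof is a version of the acyclicity lemma of Peskine and Szpiro \cite{PS}: the semismallness of $X^-$ bounds a projective dimension from above, and that of $X^+$ bounds a depth from below.

\begin{Prop}\label{Prop:Tor}
$\Tor_i^{A_-}(B_{+-},B_{-0})=0$ for $i>0$.
\end{Prop}
\begin{proof}
By Lemma \ref{Lem:basic}(1),
$$B_{+-}\otimes^L_{A_-}B_{-0}=\RHom_{A_-^{opp}}(\RHom_{A_-}(B_{-0},A_-),B_{+-}),$$
and the inner complex has cohomology $E^i:=H^i(X^-,\D^-_{0-})$. The group $\Ext^j(E^i,B_{+-})$ contributes to cohomological degree $j-i$. So it suffices to show that this group vanishes for $j<i$. Put $G:=\gr B_{+-}=\Gamma(X^+,\Str(2k\chi))$. Passing to good filtrations, we reduce to
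\begin{equation}\label{eq:ext}
\Ext^j_{\C[Y]}(\gr E^i,G)=0\quad\text{for }j<i.
\end{equation}

The module $\gr E^i$ is a subquotient of $H^i(X^-,\Str(k\chi))$. By (\ref{eq:semismall}), its support has codimension at least $2i$.

The bundle $\Str(2k\chi)$ has no higher cohomology on $X^+$, so Grothendieck duality gives
$$\Ext^l_{\C[Y]}(G,\C[Y])=H^l(X^+,\Str(-2k\chi)).$$
By (\ref{eq:semismall}), this vanishes at a point $y$ of codimension $c$ whenever $l>c/2$. Since $Y$ is Gorenstein, local duality yields $\operatorname{depth}G_y\geqslant c/2$. Thus $G$ has depth at least $i$ at every point of the support of $\gr E^i$. This proves (\ref{eq:ext}).
\end{proof}

\subsection{Ideals come from codimension one}
\begin{Prop}\label{Prop:codim}
Let $I$ be a nonzero prime ideal of $\A_\lambda$. There is a prime ideal $\mathcal{P}\subset\A_\param$ whose image in $\A_\lambda$ is nonzero and contained in $I$, and such that $\mathcal{P}\cap\C[\param]$ defines a hypersurface that lies in $\Sigma$ and passes through $\lambda$.
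\end{Prop}
\begin{proof}
\emph{Step 1: the candidates.} Consider the ideals $\T_\pm:=\B_{0\pm}\B_{\pm0}$ and $\T:=\T_+\T_-$ of $\A_\param$. The image of $\T$ in every $\A_\mu$ is nonzero. Let $\mathcal{P}$ be a minimal prime over $\T$, and let $Z$ be the irreducible variety defined by $\mathcal{P}\cap\C[\param]$. Then $\mathcal{P}$ generates a nonzero proper ideal of $\A_{\C(Z)}$. By Proposition \ref{Prop:spec}, $Z\subset\Sigma$, and in particular $Z\neq\param$.

Call $\mathcal{P}$ \emph{relevant} if $Z$ is a hypersurface through $\lambda$. Let $\J$ be a high power of the product of the relevant primes (so $\J=\A_\param$ if there are none). Then
$$\mathfrak{b}\J\subset\T$$
for an ideal $\mathfrak{b}\subset\C[\param]$ whose zero set has codimension at least $2$ near $\lambda$. Let $J$ be the image of $\J$ in $A_0$. Say that a left or right $A_0$-module is \emph{negligible} if a power of $J$ kills it. Since $I$ is prime, it is enough to prove that $A_0/I$ is negligible.

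\emph{Step 2: the kernel and the cokernel of (\ref{eq:mult}) are negligible.} Let $(S,\m)$ be the local ring of $\C^2$ at $0$, with coordinates $x,y$. Choose a general affine map $\C^2\to\param$ sending $0$ to $\lambda$. Then $\mathfrak{b}S\supset\m^l$ for some $l>0$. In this step we change the base to $S$, keeping the notation.

Take a free resolution $F_\bullet$ of the right $\B_{--}$-module $\B_{+-}$, and let $\Cc$ be the cone of
$$F_\bullet\otimes_{\B_{--}}\B_{-0}\to\B_{+0}.$$
It is a complex of right $\A_S$-modules in degrees $\leqslant0$, and its terms are flat over $S$. Since $\B_{+-}$ is flat, $F_\bullet/\m F_\bullet$ resolves $B_{+-}$. So the cohomology of $\Cc/\m\Cc$ in degrees $-1$ and $0$ is the kernel and the cokernel of (\ref{eq:mult}). By Proposition \ref{Prop:Tor},
\begin{equation}\label{eq:fiber}
H^i(\Cc/\m\Cc)=0\quad\text{for }i\leqslant-2.
\end{equation}

For $u\in\B_{0-}$ and $u'\in\B_{-0}$, right multiplication by $uu'$ on $\Cc$ factors through the cone of $F_\bullet\to\B_{+-}$, which is acyclic. So $H^*(\Cc)$ is killed by $\T_-$, and hence by $\m^l\J$.

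It follows that $H^*(\Cc/x\Cc)$ is killed by $y^{2l}\J^2$. By (\ref{eq:fiber}), $y$ is injective on $H^i(\Cc/x\Cc)$ for $i\leqslant-1$, so these modules are killed by $\J^2$. The kernel of $x$ on $H^i(\Cc)$ is a quotient of $H^{i-1}(\Cc/x\Cc)$, so it is killed by $\J^2$ for all $i\leqslant0$. Since $H^i(\Cc)\J$ lies in the kernel of $x^l$, we get $H^i(\Cc)\J^{2l+1}=0$ for all $i$. Therefore the cohomology of $\Cc/\m\Cc$ is negligible. The same holds with $+$ and $-$ interchanged.

\emph{Step 3: induction on the degree.} We claim that the $A_0$-module $\Ext^i_{A_\pm}(B_{\pm0},N)$ is negligible for both signs, all $i$, and all unfaithful $A_\pm$-modules $N$. Assume this in degrees less than $i$. By Step 2, $\Ext^i_{A_+}(B_{+0},N)$ agrees with $\Ext^i_{A_+}(B_{+-}\otimes_{A_-}B_{-0},N)$ up to negligible modules. By Proposition \ref{Prop:Tor}, there is a spectral sequence
$$\Ext^p_{A_-}\big(B_{-0},\Ext^q_{A_+}(B_{+-},N)\big)\Rightarrow\Ext^{p+q}_{A_+}(B_{+-}\otimes_{A_-}B_{-0},N).$$
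The terms with $q=0$ vanish by Proposition \ref{Prop:long}. The other terms with $p+q=i$ have $p<i$. They are negligible by Lemma \ref{Lem:basic}(3) and the inductive assumption. The other sign is symmetric, so the claim follows.

Now Lemma \ref{Lem:basic}(2) shows that $A_0/I$ is negligible.
\end{proof}

\subsection{Proof of the main results}
By Proposition \ref{Prop:codim}, $\Sigma$ is a union of irreducible hypersurfaces. We determine their shape from two properties of $\Sigma$.

First, $\A_{\C(\param)}$ is simple by Proposition \ref{Prop:spec}. So there is a nonzero $b\in\C[\param]$ lying in both $\B_{01}\B_{10}$ and $\B_{10}\B_{01}$. Suppose that $b$ has no zeros on $\lambda+\Z\chi$. Then $B_{ij}B_{ji}=A_i$ for all $i,j$. For a nonzero ideal $J\subset A_+$, Proposition \ref{Prop:long} gives $J=JB_{+-}B_{-+}=A_+$. So $A_+$ is simple, and so is the Morita equivalent algebra $A_0$. Therefore
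\begin{equation}\label{eq:b}
\Sigma\subset\{b=0\}+\Z\chi.
\end{equation}

Second, let $\lambda\in\Sigma$ and $\psi\in\Lambda$. By Lemma \ref{Lem:basic}(2), $A_+$ has a nonzero unfaithful module, so it is not simple. For $j\gg0$, abelian localization shows that $\A_{\lambda+\psi+j\chi}$ is Morita equivalent to $A_+$. The same argument applies on $X^-$. Hence
\begin{equation}\label{eq:shift}
\lambda+\psi+j\chi\in\Sigma\quad\text{for }|j|\gg0.
\end{equation}

Let $H\subset\Sigma$ be an irreducible hypersurface and $\Lambda_H$ its stabilizer in $\Lambda$. By (\ref{eq:b}) and (\ref{eq:shift}), each translate $H+\psi$ lies in the countable union $\{b=0\}+\Z\chi$. So, up to a shift by $\Z\chi$, it is one of the finitely many components of $\{b=0\}$. It follows that $\Lambda_H+\Z\chi$ has finite index in $\Lambda$.

The hypersurface $H$ is stable under the span $\Pi$ of $\Lambda_H$, and $\Pi+\C\chi=\param$. So $\Pi$ is a rational hyperplane, $H$ is a translate of $\Pi$, and $\chi\notin\Pi$. As $\chi$ was an arbitrary element of $\Lambda$ outside the walls, $\Pi$ is a wall. Together with Proposition \ref{Prop:codim}, this proves Theorem \ref{Thm:primes} and the first claim of Theorem \ref{Thm:main}.

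By (\ref{eq:b}), the hyperplanes in $\Sigma$ lie in finitely many orbits of $\Z\chi$. Given one of them, $H$, choose $\lambda\in H$ so that every hyperplane in $\Sigma$ that meets $\lambda+\Lambda$ is parallel to $H$. This excludes only countably many proper affine subspaces of $H$. Then (\ref{eq:shift}) gives $H+\psi+j\chi\subset\Sigma$ for $|j|\gg0$. The $\Lambda$-orbit of $H$ is a finite union of $\Z\chi$-orbits, so all but finitely many of its members lie in $\Sigma$. This finishes the proof of Theorem \ref{Thm:main}.

Finally, by Theorem \ref{Thm:main}, $\lambda\in\Sigma$ if and only if $\lambda+\Pi\subset\Sigma$ for some wall $\Pi$. So Corollary \ref{Cor:local} follows from Proposition \ref{Prop:sheaf}.

\section{Quiver case}\label{S_quiver}
\subsection{Main result in the quiver case}
Let $Q$ be a quiver of finite or affine type without loops. Let $L_\omega$ be the irreducible integrable module with highest weight $\omega\neq0$ over the corresponding Kac--Moody algebra, and let $\nu$ be a weight of $L_\omega$. Consider the quiver variety $X(\omega,\nu)$ with framing given by $\omega$ and dimension vector $\omega-\nu$. For $\lambda\in\C^{Q_0}$, let $\A_\lambda(\omega,\nu)$ be the global sections of its quantization. As in \cite[Section 3.2]{tot}, we use the symmetrized quantum comoment map, so that the period depends linearly on $\lambda$. For $\beta=\sum b_i\alpha_i$, put $\langle\lambda,\beta\rangle:=\sum b_i\lambda_i$. In the affine case, $\delta$ is the indecomposable imaginary root and $r:=(\omega,\delta)$.

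\begin{Thm}\label{Thm:quiver}
The algebra $\A_\lambda(\omega,\nu)$ is not simple if and only if one of the following holds, for one of the two signs.
\begin{enumerate}
\item There is a real root $\beta$ such that $(\nu,\beta)\geqslant0$, $\nu+\beta$ is a weight of $L_\omega$, and $\pm\langle\lambda,\beta\rangle\in\frac12(\nu,\beta)+\Z_{>0}$.
\item $Q$ is affine and $\pm\langle\lambda,\delta\rangle-\frac r2$ is a nonnegative rational number with denominator $m$, where $mr>1$ and $\nu+m\delta$ is a weight of $L_\omega$.
\end{enumerate}
\end{Thm}

We use the following known results.
\begin{itemize}
\item[(a)] The Weyl group, acting simultaneously on $\lambda$ and $\nu$, preserves the isomorphism class of the algebra, \cite[Section 2.2]{BL}.
\item[(b)] The algebra is not simple if and only if the slice algebra of some non-open leaf has a nonzero finite dimensional module. This follows from the restriction functors and their adjoints, \cite{BL}, as in \cite[Lemma 2.8]{tot}.
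\item[(c)] Let $\nu$ be dominant. The slice algebras have the form
$$\A_\lambda\Big(\mu,\nu+\sum_j m_j\delta\Big)\otimes\bigotimes_j\bar\A_{\langle\lambda,\delta\rangle}(m_j,r).$$
Here $\mu$ is a dominant weight of $L_\omega$, $\nu+\sum m_j\delta$ is a weight of $L_\mu$, and $\bar\A_a(m,r)$ is the quantized Gieseker space of rank $r$ and degree $m$, with period $a$ and with the Weyl algebra factor removed. All these products occur. In finite type there are no Gieseker factors. See \cite{Nak1,Nak2} for the leaves and \cite{BL} for the quantum slices.
\item[(d)] We have $\bar\A_a(1,1)=\C$. For $mr>1$, the algebra $\bar\A_a(m,r)$ has a nonzero finite dimensional module if and only if $\pm a-\frac r2$ is a nonnegative rational number with denominator $m$, \cite[Theorems 1.1, 1.2]{Gies}.
\item[(e)] Let $\mathfrak{a}$ be the subalgebra generated by the Cartan subalgebra and the root spaces of the real roots $\beta$ with $\langle\lambda,\beta\rangle\in\frac12(\nu,\beta)+\Z$. The number of simple $\D_\lambda$-modules supported on $\rho^{-1}(0)$ is the multiplicity of $\nu$ in the $\mathfrak{a}$-submodule of $L_\omega$ generated by the extremal weight spaces, \cite{BL,wall}.
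\end{itemize}

\subsection{Generic points of hyperplanes}
By Theorem \ref{Thm:main}, we only need the simplest case of (e).

\begin{Lem}\label{Lem:rank1}
Suppose that $\nu$ is not extremal and that $\lambda$ takes rational values on at most one pair of opposite real roots. Then $\A_\lambda(\omega,\nu)$ has a nonzero finite dimensional module if and only if there are a real root $\beta$ and $s\in\Z_{>0}$ such that $(\nu,\beta)\geqslant0$, the weight $\nu+s\beta$ is extremal, and
$$\pm\langle\lambda,\beta\rangle\in\tfrac12(\nu,\beta)+s+\Z_{\geqslant0}.$$
\end{Lem}
\begin{proof}
As in \cite[Lemma 3.7]{tot}, such a module exists if and only if $R\Gamma(M)\neq0$ for some simple $\D_\lambda$-module $M$ supported on $\rho^{-1}(0)$. By (e), there is no simple module with this support unless $\mathfrak{a}$ has roots $\pm\beta$ and $\nu$ lies on a $\beta$-string with extremal ends. In that case there is exactly one. Choose the sign of $\beta$ so that $(\nu,\beta)\geqslant0$. Let $\nu+s\beta$, $s>0$, be an end of the string, and put $N:=(\nu,\beta)+2s$.

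By (a), we may assume that $\beta$ is a simple root. The variety $X(\omega,\nu+s\beta)$ is a point, and its Hecke correspondence with $X(\omega,\nu)$ is a Lagrangian subvariety $\Gr(s,N)\subset X(\omega,\nu)$, \cite{Nak1}. The period restricts to $a\,c_1(\Str(1))$ with $a=\pm\langle\lambda,\beta\rangle\in\frac N2+\Z$, and the canonical bundle is $\Str(-N)$.

By \cite{BGKP}, a line bundle on a smooth projective Lagrangian quantizes to a module if its Chern class is the restriction of the period plus half of the canonical class. So $\Str(a-\frac N2)$ quantizes. The resulting module has no self-extensions, because $H^1(\Str)=H^0(\Omega^1)=0$ on the Grassmannian. Hence it is equivariant for the contracting action, and it defines the simple module $M$.

By Bott's theorem, the cohomology of $\Str(l)$ vanishes for $-N<l<0$. For all other $l$ it is nonzero and sits in a single degree. So $R\Gamma(M)\neq0$ exactly when $|a|\geqslant\frac N2$.
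\end{proof}

\subsection{Proof of Theorem \ref{Thm:quiver}}
By (a), we may assume that $\nu$ is dominant. The image of the period map $\C^{Q_0}\to\param$ contains an ample class, so it lies in no wall. By Theorem \ref{Thm:main}, the parameters with a non-simple algebra form a countable union of hyperplanes in $\C^{Q_0}$. So do the parameters satisfying (1) or (2). It is therefore enough to compare the two sets at a very general point $\lambda$ of an arbitrary hyperplane. Such a point takes rational values on at most one pair of opposite real roots.

Suppose the algebra is not simple. By (b) and (c), some factor of a slice algebra is different from $\C$ and has a nonzero finite dimensional module. Recall that the weights of $L_\mu$ are weights of $L_\omega$, and that in the affine case the set of weights is stable under subtracting $\delta$. If the factor is a Gieseker algebra, (d) gives (2). Otherwise Lemma \ref{Lem:rank1} gives (1).

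Conversely, assume (2). Taking $\mu=\nu+m\delta$ in (c), we get the slice algebra $\bar\A_{\langle\lambda,\delta\rangle}(m,r)$, and (d) applies. Now assume (1), and let $\mu$ be the dominant conjugate of $\nu+\beta$. Then $\nu$ is a non-extremal weight of $L_\mu$. The slice algebra $\A_\lambda(\mu,\nu)$ has a nonzero finite dimensional module by Lemma \ref{Lem:rank1} with $s=1$. In both cases $\A_\lambda(\omega,\nu)$ is not simple, by (b). \qed

\begin{Rem}
Let $Q$ be the McKay quiver of a nontrivial finite group $\Gamma_1\subset\operatorname{SL}_2(\C)$, and take $\omega=\omega_0$, $\nu=\omega_0-n\delta$. Then $\A_\lambda(\omega,\nu)$ is the spherical symplectic reflection algebra of $\mathfrak{S}_n\ltimes\Gamma_1^n$. By Theorem \ref{Thm:quiver}, $\lambda$ is totally aspherical if and only if
\begin{itemize}
\item $\langle\lambda,\beta\rangle\notin\frac12|b_0|+\Z_{>0}$ for all real roots $\beta$ with $|b_0|<n$, and
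\item $\langle\lambda,\delta\rangle-\frac12$ is not a rational number outside $(-1,0)$ with denominator in $\{2,\ldots,n\}$.
\end{itemize}
For cyclic $\Gamma_1$, this shows that the sufficient condition of \cite[Theorem 3.1]{tot} becomes necessary and sufficient once the roots with $|b_0|\geqslant n$ are discarded.
\end{Rem}

\begin{Rem}
Rouquier's conjecture, \cite[Section 2.6]{tot}, predicts a totally aspherical parameter in each integral coset for a complex reflection group. It does not extend to symplectic reflection groups. Let $\Gamma_1$ be the quaternion group, so that $Q$ has type $\tilde D_4$. Let $\lambda$ be integral at the three outer vertices of $D_4$ and lie in $\frac12+\Z$ at the central vertex. Then $\lambda$ takes integer values on the three outer simple roots and on the highest root of $D_4$, and these four values cannot all vanish. So no parameter in this coset is totally aspherical.
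\end{Rem}

\begin{thebibliography}{BVWZ}
\bibitem[BGKP]{BGKP} V. Baranovsky, V. Ginzburg, D. Kaledin, J. Pecharich, \emph{Quantization of line bundles on Lagrangian subvarieties}. Selecta Math. 22 (2016).
\bibitem[BL]{BL} R. Bezrukavnikov, I. Losev, \emph{Etingof's conjecture for quantized quiver varieties}. Invent. Math. 223 (2021). arXiv:1309.1716.
\bibitem[BJ]{BJ} W. Borho, J.C. Jantzen, \emph{\"Uber primitive Ideale in der Einh\"ullenden einer halbeinfachen Lie-Algebra}. Invent. Math. 39 (1977).
\bibitem[BPW]{BPW} T. Braden, N. Proudfoot, B. Webster, \emph{Quantizations of conical symplectic resolutions I: local and global structure}. Ast\'erisque 384 (2016).
\bibitem[BVWZ]{BVWZ} N. Budur, R. van der Veer, L. Wu, P. Zhou, \emph{Zero loci of Bernstein--Sato ideals}. Invent. Math. 225 (2021).
\bibitem[K]{Kal} D. Kaledin, \emph{Symplectic singularities from the Poisson point of view}. J. Reine Angew. Math. 600 (2006).
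\bibitem[KL]{KL} G. Krause, T. Lenagan, \emph{Growth of algebras and Gelfand--Kirillov dimension}. Graduate Studies in Mathematics 22, AMS, 2000.
\bibitem[L1]{tot} I. Losev, \emph{Totally aspherical parameters for Cherednik algebras}. arXiv:1409.3965.
\bibitem[L2]{sraco} I. Losev, \emph{Completions of symplectic reflection algebras}. arXiv:1001.0239.
\bibitem[L3]{Gies} I. Losev, \emph{Etingof conjecture for quantized quiver varieties II: affine quivers}. arXiv:1405.4998.
\bibitem[L4]{wall} I. Losev, \emph{Wall-crossing functors for quantized symplectic resolutions: perversity and partial Ringel dualities}. arXiv:1604.06678.
\bibitem[L5]{orbit} I. Losev, \emph{Deformations of symplectic singularities and Orbit method for semisimple Lie algebras}. arXiv:1605.00592.
\bibitem[L6]{der} I. Losev, \emph{Derived equivalences for Symplectic reflection algebras}. arXiv:1704.05144.
\bibitem[LMM]{LMM} I. Losev, L. Mason-Brown, D. Matvieievskyi, \emph{Unipotent ideals and Harish-Chandra bimodules}. arXiv:2108.03453.
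\bibitem[MV]{MV} I. Musson, M. Van den Bergh, \emph{Invariants under tori of rings of differential operators and related topics}. Mem. Amer. Math. Soc. 136 (1998).
\bibitem[Nak1]{Nak1} H. Nakajima, \emph{Quiver varieties and Kac--Moody algebras}. Duke Math. J. 91 (1998).
\bibitem[Nak2]{Nak2} H. Nakajima, \emph{Quiver varieties and branching}. SIGMA 5 (2009).
\bibitem[Nam]{Nam} Y. Namikawa, \emph{Poisson deformations and birational geometry}. J. Math. Sci. Univ. Tokyo 22 (2015).
\bibitem[PS]{PS} C. Peskine, L. Szpiro, \emph{Dimension projective finie et cohomologie locale}. Publ. Math. IH\'ES 42 (1973).
\end{thebibliography}
\end{document}
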